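\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\setlist[enumerate,1]{label=\upshape{(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\Op}{\mathsf{T}}
\newcommand{\wl}{\mathsf{w}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\osc}{osc}

\title[Lagrangian flow through singularities]{Lagrangian mean curvature flow through singularities in ALE spaces}
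\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed connected embedded almost calibrated Lagrangian surface in a hyperk\"ahler ALE four-manifold evolves for all time by an integral Brakke flow that remains Lagrangian. Its calibration energy tends to zero, and it converges to the special Lagrangian cycle in its homology class. No symmetry, smallness, or restriction on the singularities is assumed. In the Eguchi--Hanson space, the flow is eventually smooth and converges smoothly to the zero section. We obtain the flow as the classical limit of ordinary differential equations for large matrices, in which the Lagrangian condition becomes an exactly preserved algebraic relation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mean curvature flow in a Calabi--Yau manifold preserves the Lagrangian condition while it is smooth \cite{Smo}, and Thomas and Yau \cite{TY} proposed it as a way of reaching special Lagrangians. However, singularities do form \cite{Nev,LO2}. Joyce's program \cite{Joy} therefore asks for a flow that passes through them and remains Lagrangian. The goal of this paper is to construct such a flow, in the sense of Brakke, in all hyperk\"ahler ALE four-manifolds.

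Miura and Rupp \cite{MR} measure the distance from calibrated geometry by the \emph{calibration energy}, and prove that smooth proper flows in Euclidean space dissipate it. This leaves open whether a flow can be followed, through its singularities, until the energy is exhausted. Along our flow the energy does tend to zero.

\subsection{Lagrangian Brakke flows}

Let $X$ be a hyperk\"ahler ALE four-manifold, with complex structures $I_1,I_2,I_3$ and K\"ahler forms $\omega_1,\omega_2,\omega_3$. We regard it as a Calabi--Yau surface with $J=I_1$, symplectic form $\omega_1$, and $\Omega=\omega_2+i\omega_3$. On an oriented Lagrangian plane, $\Omega$ takes the value $e^{i\theta}$, where $\theta$ is the \emph{Lagrangian angle}. A Lagrangian is \emph{almost calibrated} if $|\theta|<\pi/2$, after multiplying $\Omega$ by a unit constant. An integral current is \emph{Lagrangian} if almost all of its tangent planes are.

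\begin{definition}\label{def:flow}
A \emph{Lagrangian Brakke flow} starting from $L$ is a family $(\mu_t,S_t)_{t\ge0}$ with the following properties.
\begin{enumerate}
\item The $S_t$ are Lagrangian integral $2$-cycles in a fixed compact set. They are continuous in $t$ for the flat topology, and $S_0=L$.
\item The $\mu_t$ are Radon measures with $\mu_t\ge\|S_t\|$. Equality holds for $t=0$ and for almost every $t$.
\item The associated varifolds have mean curvature $H\in L^2(d\mu_t\,dt)$, and for all $0\le t_1<t_2$ and $0\le\varphi\in C^2_c(X)$,
\begin{equation}\label{eq:brakke}
\mu_{t_2}(\varphi)-\mu_{t_1}(\varphi)\le\int_{t_1}^{t_2}\!\!\int\big(d\varphi(H)-\varphi|H|^2\big)\,d\mu_t\,dt .
\end{equation}
\end{enumerate}
\end{definition}

For a closed almost calibrated $L$, let $\bar\theta=\arg\int_L\Omega$ and $\phi=\operatorname{Re}(e^{-i\bar\theta}\Omega)$. The calibration energy of the flow, in the sense of \cite{MR}, is
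\[
\E(t)=\mu_t(X)-S_t(\phi).
\]
For almost every $t$ it equals $\int(1-\cos(\theta-\bar\theta))\,d\mu_t$.

\subsection{Existence and convergence}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $L\subset X$ be a closed connected embedded almost calibrated Lagrangian, with $\theta_-\le\theta\le\theta_+$. Then there is a Lagrangian Brakke flow starting from $L$ with the following properties.
\begin{enumerate}
\item For every $t$, we have $\theta_-\le\theta\le\theta_+$ on $S_t$. For almost every $t$, the angle has a weak gradient and $H=J\nabla\theta$.
\item The flow agrees with the classical flow as long as the latter is smooth and embedded.
\item We have $\int_0^\infty\E(t)\,dt<\infty$ and $\E(t)=o(1/t)$. As $t\to\infty$,
\[
S_t\to S_\infty,\qquad \mu_t\rightharpoonup\|S_\infty\|,
\]
where $S_\infty$ is the unique $\phi$-calibrated integral cycle homologous to $L$.
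\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:smooth}
Suppose in addition that $[L]$ is not a sum of two or more classes of special Lagrangian spheres of phase $\bar\theta$. Then the flow is smooth and embedded for large $t$, and converges smoothly to a special Lagrangian sphere. This applies to every such $L$ in the Eguchi--Hanson space.
\end{corollary}

Under a circle symmetry, long-time existence and convergence were proved by Lotay and Oliveira \cite{LO1,LO2}; see also \cite{LT}. Without symmetry, convergence is known for $C^1$-small perturbations of the zero section in the Eguchi--Hanson space \cite{TW}. Lotay and Schulze \cite{LS} extended such stability results to the Brakke flows given by elliptic regularization \cite{Ilm}, but those flows are not known to stay Lagrangian.

Lagrangian continuations have been constructed for particular singularities. These include neck pinches, by Lotay, Schulze, and Sz\'ekelyhidi \cite{LSS} (see also \cite{Sze}), and certain conical singularities \cite{BM,Gho}. Variational alternatives to the flow are developed in \cite{SW,Li}. To our knowledge, Theorem \ref{thm:main} is the first global existence theorem for a Lagrangian flow in these spaces with no hypothesis of symmetry, smallness, or singularity type.

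The theorem does not give all of Joyce's conjecture. We do not show that singular times are discrete or that the Floer-theoretic class is preserved, and we claim no uniqueness. Indeed, for unstable $L$ Joyce predicts a splitting into pieces of different phases, as in \cite{LO2}, whereas our flow always reaches a single phase. Compact Calabi--Yau surfaces are not covered.

\subsection{Matrix approximation}

Kronheimer \cite{Kro} realized $X$ as a space of matrices solving three moment map equations $\Phi_j=\zeta_j$. We replace $L$ by matrices of size about $1/\hbar$ solving
\[
\Phi_1\approx\zeta_1,\qquad\Phi_2\approx\zeta_2+\hbar,\qquad\Phi_3=\zeta_3+\hbar T .
\]
These equations encode $(\omega_1,\omega_2,\omega_3)|_L=(0,1,\tan\theta)\,\omega_2|_L$. The first two form one holomorphic equation, which conjugation preserves exactly. We evolve the matrices by conjugation, so no singularity can form, and then let $\hbar\to0$.

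Joyce expects that immersed Lagrangians may admit no continuation at all, so some global property of $L$ has to enter. Here it is the solvability of the holomorphic equation, which we deduce from embeddedness in Lemma \ref{lem:gap}.

Several ideas have earlier sources. Approximating surfaces by matrices goes back to membrane theory \cite{dWHN}, and the use of Kronheimer's matrices for branes to \cite{DM}. The description of Lagrangians as modules over a quantized algebra appears in \cite{GW}. The analogy with moment map flows underlies \cite{Don,TY}, and flows of quiver representations are compared with Lagrangian flows in \cite{HKKP}. The matrix signature used in the appendix is from \cite{BD}. Our contribution is to turn this picture into a convergent approximation of mean curvature flow.

\subsection{Organization}

Section \ref{sec:matrix} constructs the initial matrices, and Section \ref{sec:flow} studies their evolution. Section \ref{sec:limit} identifies the limit at a fixed time. The main results are proved in Section \ref{sec:proof}. The appendix contains an integrality lemma.

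\section{Matrix approximation}\label{sec:matrix}

\subsection{Preliminaries and notation}

Let $Q=\R^4$ carry the forms $\omega_j=\langle I_j\cdot,\cdot\rangle$ given by
\[
\omega_1=dx_{01}+dx_{23},\qquad\omega_2=dx_{02}+dx_{31},\qquad\omega_3=dx_{03}+dx_{12}.
\]
Let $\Gamma\subset SU(2)$ be a finite group preserving them, $R$ its regular representation, and $e=|\Gamma|^{-1}\sum_\gamma\gamma$. An operator on a unitary $\Gamma$-module $V$ is \emph{invariant} if it commutes with $\Gamma$. We set $M(V)=(Q\otimes\operatorname{Herm}V)^\Gamma$.

We use the trace $\tau=|\Gamma|^{-1}\Tr$ on $R$. On the modules $V=V_\hbar$ constructed below, whose dimension is comparable to $1/\hbar$, we use $\tau=2\pi\hbar|\Gamma|^{-1}\Tr$. The norms $\|\cdot\|_p$ refer to $\tau$, and $\|\cdot\|=\|\cdot\|_2$. Thus $\|u\|_\infty\lesssim\hbar^{-1/p}\|u\|_p$. The norm $\|\cdot\|_\HS$ refers to $\Tr$. Implicit constants never depend on $\hbar$, and the index $\hbar$ is usually omitted.

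For $B=(B_a)\in M(V)$, define
\[
\delta u=-i[B,u],\qquad\nabla u=\hbar^{-1}\delta u,\qquad\{u,u'\}=-i\hbar^{-1}[u,u'],
\]
and $\Phi_j(B)=-i\sum_{a<b}\omega_j^{ab}[B_a,B_b]$. We write $\Phi_\C=\Phi_1+i\Phi_2$, and similarly $\omega_\C,\zeta_\C$. The $I_3$-holomorphic coordinates are $Z_1=B_0+iB_3$ and $Z_2=B_1+iB_2$. For invariant $u$, direct computation gives
\begin{gather}
d\Phi_j(v)=\delta^*I_jv,\qquad d\Phi_j(\delta u)=-i[\Phi_j,u],\label{eq:moment}\\
[Z_1,Z_2]=i\Phi_\C,\qquad\textstyle\sum_k[Z_k,Z_k^*]=2\Phi_3,\label{eq:Z}\\
\|\delta u\|^2=\textstyle\sum_k\|[Z_k,u]\|^2+\tau(\Phi_3[u,u^*]).\label{eq:bog}
\end{gather}
If $u=u_1+iu_2$ with $u_1,u_2$ Hermitian, the two terms on the right of \eqref{eq:bog} are $\|\delta u_1+I_3\delta u_2\|^2$ and $2\omega_3(\delta u_1,\delta u_2)$.

For a Hermitian tuple $Y$ and a Schwartz function $\varphi$, we use the Weyl calculus $\varphi(Y)=\int\hat\varphi(k)e^{ik\cdot Y}dk$. Its derivative in $Y$ is
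\[
D\varphi[\xi]=\int\hat\varphi(k)\int_0^1e^{isk\cdot Y}(ik\cdot\xi)e^{i(1-s)k\cdot Y}ds\,dk .
\]
This is bounded on every $L^p$, and $[\varphi(Y),u]=D\varphi[[Y,u]]$. Duhamel's formula gives
\begin{equation}\label{eq:duh}
\|e^{ik\cdot Y}e^{il\cdot Y}-e^{i(k+l)\cdot Y}\|_p\lesssim|k||l|\max_{a,b}\|[Y_a,Y_b]\|_p .
\end{equation}
For a function $k$ of one variable, $k^{[1]}$ is its divided difference. With $\mathsf L,\mathsf R$ denoting left and right multiplication,
\[
k(U)-k(T)=k^{[1]}(\mathsf L_U,\mathsf R_T)(U-T),\qquad\nabla k(f)=k^{[1]}(\mathsf L_f,\mathsf R_f)\nabla f .
\]

\subsection{Kronheimer's construction}

By \cite{Kro}, there are $\Gamma$ and Hermitian central elements $\zeta_j\in\C[\Gamma]$, traceless on $R$, such that
\[
X=\{B\in M(R)\mid\Phi_j(B)=\zeta_j\}/U(R)^\Gamma .
\]
On this level set, only scalars commute with $B$ and $\Gamma$, and $d\Phi$ maps onto the triples of traceless invariant Hermitian operators. The forms $\omega_j$ on $X$ pull back to those of $M(R)$. The metric is that of the $I_j$-invariant space of \emph{horizontal} vectors, which are tangent to the level set and orthogonal to the orbits. There is a tautological bundle $\cR\to X$ with fiber $R$, and a tautological section $b$ of $M(\cR)$.

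The intersection form of $X$ is negative definite. For each complex structure, the compact irreducible curves are smooth spheres with linearly independent classes. Since $[L]^2=-\chi(L)$ and $[L]\ne0$, the surface $L$ is a sphere.

Call $I_3$ \emph{regular} if $\omega_\C$ is nonzero on every class of square $-2$. The same notion applies to any complex structure in the twistor sphere, after rotating the $I_j$. All but finitely many are regular. Multiplying $\Omega$ by a unit constant close to $1$, we may assume that $I_3$ is regular. Put
\[
E=[Z_1,Z_2]-i\zeta_\C,\qquad\cS=(\C\langle Z_1,Z_2\rangle\rtimes\Gamma)/(E),
\]
and let $\cZ$ be the center of $\cS$. We use the following results of \cite{CBH} and \cite[Theorems 1.3, 1.7, 3.1, 3.3]{EG}.
\begin{enumerate}[label=(A\arabic*)]
\item For the degree filtration, $\operatorname{gr}\cS=\C[z_1,z_2]\rtimes\Gamma$ and $\operatorname{gr}\cZ=\C[z_1,z_2]^\Gamma$. Also $e\cS e=e\cZ$.
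\item Every simple $\cS$-module is isomorphic to $R$ as a $\Gamma$-module. Hence $1=\sum a_ib_i$ for some $a_i\in\cS e$ and $b_i\in e\cS$.
\item $\cZ$ is the coordinate ring of the smooth affine surface $(X,I_3)$.
\end{enumerate}

We lift elements of $\cZ$ to invariant noncommutative polynomials of the same degree, so that they can be evaluated on any $B$. Three generators of $\cZ$ give a proper embedding $y\colon X\to\C^3=\R^6$, and we identify $X$ with its image. The real and imaginary parts of their values at $B$ form an invariant Hermitian tuple $Y=Y(B)$.

\subsection{Initial data}

Consider a round sphere with area form $\sigma$ and a smooth map from it to $X$. The pullback of $\cR$ is equivariantly isomorphic to a sum of irreducible $\Gamma$-modules tensored with $SU(2)$-homogeneous line bundles. Let $D$ be the resulting connection, and put
\[
V=H^0(\mathcal O(N)\otimes\cR),\qquad\hbar=\frac1{2\pi N}\int\sigma .
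\]
A section $a$ of $\End\cR$ defines a Toeplitz operator $\Op_a$ on $V$. By \cite{MM}, we have $\Op_a^*=\Op_{a^*}$, $\|\Op_a\|_\infty\le\sup|a|$, and $\tau(\Op_a)\to\int\tau(a)\sigma$. Moreover, in operator norm,
\begin{equation}\label{eq:toep}
\begin{gathered}
\Op_a\Op_{a'}=\Op_{aa'+\hbar C_1(a,a')+\hbar^2C_2(a,a')}+O(\hbar^3),\\
\tau\big(C_1(a,a')-C_1(a',a)\big)=i\,\tau(D_1a\,D_2a'-D_2a\,D_1a').
\end{gathered}
\end{equation}
Here the $C_r$ are bidifferential operators that preserve scalar sections, and $D_1,D_2$ refer to a frame on which $\sigma=1$. The complex structure of the sphere is chosen to produce this sign.

\begin{lemma}\label{lem:first}
There is a section $b'$ of $M(\cR)$ such that
\[
\Phi_j(\Op_{b+\hbar b'})=\zeta_j+\hbar\Op_{\omega_j/\sigma}+O(\hbar^2).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:toep}, the symbol at order $\hbar$ is $d\Phi_j(b')$ plus a term of trace $\omega_j(D_1b,D_2b)$. The vectors $D_kb$ are tangent to the level set, so this trace is $\omega_j/\sigma$. Choose $b'$ to cancel the traceless part.
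\end{proof}

\begin{lemma}\label{lem:bracket}
For $A,A'\in\cZ$, write $[A,A']=\sum p_iEq_i$. Then $\sum p_iq_i=(dA\wedge dA')/\omega_\C$ on $X$. The same holds for every regular complex structure.
\end{lemma}

\begin{proof}
Evaluate the identity on $\Op_{b+\hbar b'}$, for a sphere through a given point at which $\omega_\C/\sigma\neq0$. At order $\hbar$ it reads $(dA\wedge dA')/\sigma=(\omega_\C/\sigma)\sum p_iq_i$.
\end{proof}

From now on the sphere is $L$, with $\sigma=\omega_2|_L$. It is identified with a round sphere by Moser's theorem.

\begin{lemma}\label{lem:gap}
Let $B=\Op_{b+\hbar b'+\hbar^2b''}$, with $b'$ as in Lemma \ref{lem:first}. For small $\hbar$, every traceless invariant $u$ satisfies $\sum_k\|[Z_k,u]\|^2\gtrsim\hbar^2\|u\|^2$.
\end{lemma}

\begin{proof}
Suppose that $\|u\|=1$ and $\|[Z_k,u]\|=o(\hbar)$ along a sequence. By \eqref{eq:toep} and Duhamel's formula, $\varphi(Y)=\Op_{\varphi|_L}+O(\hbar)$. Since $L$ is embedded, every smooth function $\psi$ on $L$ is such a restriction. Hence
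\begin{equation}\label{eq:comm}
\|[\Op_\psi,u]\|\le C_\psi(\|\delta u\|+\hbar).
\end{equation}
We have $\Phi_3=\zeta_3+\hbar\Op_{\tan\theta}+O(\hbar^2)$, and $\zeta_3$ commutes with $u$. Thus \eqref{eq:bog} and \eqref{eq:comm} give $\|\delta u\|\lesssim\hbar$.

The generators of $SU(2)$ on $V$ have the form $\hbar^{-1}\Op_\psi+O(1)$. By \eqref{eq:comm}, the part of $u$ of spin greater than $l$ therefore has norm $O(1/l)$. For fixed $l$, the map $\Op$ is asymptotically isometric from the sections of spin at most $l$ to the corresponding part of $\End V$. It is onto, since the dimensions agree for large $N$. Along a subsequence we obtain an invariant $L^2$ section $u_\infty$ of norm one with
\[
\tau(\Op_au)\to\int\tau(au_\infty)\sigma\qquad\text{for all smooth }a.
\]

Since $\delta u\to0$, the section $u_\infty$ commutes with $b$ and is scalar. Its mean is zero. For $A\in\cZ$ and scalar $\psi$,
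\[
\int u_\infty\,dA\wedge d\psi=\lim\tau(u\{A,\Op_\psi\})=\lim\tau(\Op_\psi\{u,A\})=0 .
\]
As $\omega_\C|_L=i\sigma$, the forms $dA$ span $T^*L\otimes\C$. Hence $u_\infty$ is constant, a contradiction.
\end{proof}

\begin{proposition}\label{prop:initial}
Along a sequence $\hbar\to0$ there are $B\in M(V)$ such that, in operator norm:
\begin{enumerate}
\item $B=\Op_b+O(\hbar)$, and $\Phi_3(B)=\zeta_3+\hbar T$ with $T=\Op_{\tan\theta}+O(\hbar^{1/2})$;
\item $\Phi_\C(B)=\lambda$ for a central element $\lambda=\zeta_\C+i\hbar+O(\hbar^2)$ of $\C[\Gamma]$;
\item $|\Tr(P\lambda)|\ge\hbar^K$ for all invariant projections $P\ne0,1$, where $K$ is fixed.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider $B^0=\Op_{b+\hbar b'+\hbar^2b''}$. The traceless part of the symbol of $\Phi_\C(B^0)$ at order $\hbar^2$ can be removed by the choice of $b''$. We may also add to $b'$ any section $v$ tangent to the level set. By \eqref{eq:toep}, this changes the trace at order $\hbar^2$ by
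\[
\omega_\C(D_1b,D_2v)+\omega_\C(D_1v,D_2b)=d(\iota_{\bar v}\omega_\C|_L)/\sigma ,
\]
where $\bar v$ is the image of $v$ in $TX$. The curvature of $D$ does not contribute, because orbit directions are $\omega_j$-orthogonal to $v$. Taking $\bar v\in TL+I_3TL$, we can make $\iota_{\bar v}\omega_\C|_L$ any complex $1$-form. So the trace can be made constant, and
\[
\Phi_\C(B^0)=\lambda_0+O(\hbar^3),\qquad\lambda_0=\zeta_\C+i\hbar+O(\hbar^2)\text{ central}.
\]
Since $\Tr\Phi_\C=0$, we may assume $\Tr_V\lambda_0=0$.

In the representation ring, $[V]=\beta_0+n[R]$, where $n=\dim eV$ and $\beta_0$ is independent of $N$. We have $\beta_0\ne0$, because $\Tr_R\lambda_0\neq0$. Restrict to large prime $n$, so that $[V]$ is primitive. For $P\neq0,1$, the class $[PV]$ is then not proportional to $[V]$. Hence the form $\lambda\mapsto\Tr(P\lambda)$ has norm $\gtrsim\hbar$ on the hyperplane $\{\Tr_V\lambda=0\}$. The number of these forms is polynomial in $1/\hbar$. By comparing volumes, we find $\lambda=\lambda_0+O(\hbar^3)$ in the hyperplane satisfying (iii).

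The error $\Phi_\C(B^0)-\lambda$ is traceless, with Hilbert--Schmidt norm $O(\hbar^{5/2})$. Lemma \ref{lem:gap}, applied to $u^*$, bounds the adjoint of $d\Phi_\C$ from below. So $d\Phi_\C$ has a right inverse of norm $O(1/\hbar)$ on traceless operators. The quadratic remainder satisfies $\|\Phi_\C(v)\|_\HS\lesssim\|v\|_\HS^2$. The contraction principle gives $v$ with $\|v\|_\HS\lesssim\hbar^{3/2}$ and $\Phi_\C(B^0+v)=\lambda$. Take $B=B^0+v$.
\end{proof}

\section{The matrix flow}\label{sec:flow}

\subsection{Dissipation}

Let $\eps=\hbar^{1/2}$ and $T=(\Phi_3(B)-\zeta_3)/\hbar$. Define the invariant Hermitian operator $f=f(B)$, with $\|f\|_\infty<\pi/2$, by
\begin{equation}\label{eq:f}
\tan f+\eps\nabla^*\nabla f=T .
\end{equation}
It is the minimizer of the strictly convex function $\tau(-\log\cos f-Tf)+\frac\eps2\|\nabla f\|^2$, and depends smoothly on $B$. Write $U=\tan f$. Starting from Proposition \ref{prop:initial}, we solve
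\begin{equation}\label{eq:flow}
\dot B=I_3\nabla f,\qquad\text{that is,}\qquad\dot Z_k=\hbar^{-1}[Z_k,f].
\end{equation}
Then $Z_k(t)=g^{-1}Z_k(0)g$, where $\dot g=gf/\hbar$ and $g(0)=1$. Since $f$ is bounded, the solution exists for all time. Since $\lambda$ is central, $\Phi_\C=\lambda$ for all time. By \eqref{eq:moment},
\begin{equation}\label{eq:T}
\dot T=-\nabla^*\nabla f=(U-T)/\eps .
\end{equation}

\begin{lemma}\label{lem:diss}
The spectra of $T$ and $U$ stay in $[\tan\theta_--o(1),\tan\theta_++o(1)]$. With
\[
\cD(t)=\|\nabla f\|^2+\eps^{-1}\|U-T\|^2+\eps^{-2}\|\delta T\|^2,
\]
we have $\int_0^\infty\cD\,dt\lesssim1$. Moreover, $\|\nabla f\|^2\lesssim\eps^{-1}$ and $\|\delta T\|^2\lesssim\eps$ for all $t$.
\end{lemma}

\begin{proof}
The expectation of $\nabla^*\nabla f$ in a top eigenvector of $f$ is nonnegative. Hence $\max U\le\max T$ by \eqref{eq:f}, and $\max T$ is nonincreasing by \eqref{eq:T}. The minima are treated in the same way. Pairing \eqref{eq:f} with $f$ gives $\eps\|\nabla f\|^2\lesssim1$. Since $\tan^{[1]}\ge1$,
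\[
\tfrac12\partial_t\|T\|^2=-\langle\nabla U,\nabla f\rangle-\eps^{-1}\|U-T\|^2\le-\|\nabla f\|^2-\eps^{-1}\|U-T\|^2 .
\]
Finally, $\partial_t(\delta T)=-i[\dot B,T]+(\delta U-\delta T)/\eps$, and so
\[
\partial_t\|\delta T\|\le-\eps^{-1}\|\delta T\|+C\|\nabla f\| .
\]
Initially $\|\delta T\|\lesssim\eps$. Both bounds on $\delta T$ follow by integration.
\end{proof}

\subsection{Moment bounds}

\begin{lemma}\label{lem:moments}
On bounded time intervals, $\|B\|_p\lesssim1$ for every $p<\infty$. Also $\|\nabla A\|\lesssim1$ for every $A$ in the center $\cZ$ associated with any regular complex structure.
\end{lemma}

In particular, $\|B\|_\infty\lesssim\hbar^{-\kappa}$ for every $\kappa>0$.

\begin{proof}
Let $M_p=1+\|B\|_p$, and let $A\in\cZ$ have degree $d$. By (A1), $[Z_k,A]$ is a sum of terms $p_iEq_i$ with $\deg p_i+\deg q_i\le d-1$. We have $\|E\|_\infty\lesssim\hbar$ and $\|[A,A^*]\|_1\lesssim M_{2d}^{d-1}\|\delta A\|$. Thus \eqref{eq:bog} gives
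\begin{equation}\label{eq:A}
\|\nabla A\|\lesssim M_{2d}^{d-1},\qquad\|[A,A^*]\|_1\lesssim\hbar M_{2d}^{2d-2}.
\end{equation}
This argument applies to every regular complex structure, so it suffices to bound the $M_p$. For the structure $I_3$, \eqref{eq:flow} and \eqref{eq:A} give
\begin{equation}\label{eq:dA}
\partial_t\|A\|^2=-2\hbar^{-1}\tau(f[A,A^*])\lesssim M_{2d}^{2d-2}.
\end{equation}

Next we show that commutators are of lower order. Fix $p=2q$, with $q\ge3$ divisible by $|\Gamma|!$, and let $M$ be the supremum of $M_p$ over the time interval. Put $\rho=\sum B_a^2$ and $F_{ab}=-i[B_a,B_b]$. The Jacobi identity gives $\sum_{a<b}\|F_{ab}\|^2=\sum_j\|\Phi_j\|^2$ for every $B$. Differentiating in $B$, we obtain
\[
\delta^*\delta B=-\textstyle\sum_jI_j\delta\Phi_j,\qquad\text{hence}\qquad\|\delta^*\delta B\|_p\lesssim M.
\]
By the product rule,
\[
2\textstyle\sum_{a,b}F_{ab}^2=\sum_a(B_a\,\delta^*\delta B_a+\delta^*\delta B_a\,B_a)-\delta^*\delta\rho .
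\]
Since $\tau(\rho^{q-2}\delta^*\delta\rho)\ge0$, it follows that $\tau(\rho^{q-2}F_{ab}^2)\lesssim M^{p-2}$. Also $\pm F_{ab}\le\rho$. Jensen's inequality in an eigenbasis of $F_{ab}$ then yields $\tau|F_{ab}|^q\lesssim M^{p-2}$. Consequently, reordering a word of length $n\le p$ in the $B_a$ causes an error $O(M^{n-\kappa})$ in $L^{p/n}$. Here and below $\kappa>0$ may decrease from line to line.

Each coordinate $z_k$ satisfies a relation $z_k^{|\Gamma|}=\sum_{i\ge1}c_iz_k^{|\Gamma|-i}$, with $c_i\in\C[z]^\Gamma$ homogeneous of degree $i$. Let $A_i\in\cZ$ have leading term $c_i$. By reordering and by \eqref{eq:dA} for $A_i^{q/i}$,
\[
\|A_i\|_{p/i}^{p/i}=\|A_i^{q/i}\|^2+O(M^{p-\kappa})\lesssim M^{p-\kappa}.
\]
The relation now gives $\|Z_k^{|\Gamma|}\|_{p/|\Gamma|}\lesssim M^{|\Gamma|-\kappa}$. Reordering once more, $\|Z_k\|_p^p\lesssim M^{p-\kappa}$. Hence $M\lesssim1$.
\end{proof}

\subsection{A uniform estimate for large times}

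Since $\tau(\Phi_3)=0$, the number $c=\tau(T)/\tau(1)$ is independent of time. It tends to $\tan\bar\theta$ as $\hbar\to0$.

\begin{proposition}\label{prop:long}
We have $\int_0^\infty\|f-\arctan c\|^2\,dt\lesssim1$.
\end{proposition}

\begin{proof}
We use the Kempf--Ness functional, together with a filtration argument in the spirit of \cite{UY}. Let $s=\log(gg^*)$. Up to unitary equivalence, $Z_k(t)=e^{-s/2}Z_k(0)e^{s/2}$. Define
\[
\mathcal K(t)=\|B(t)\|^2+2\tau((\zeta_3+\hbar c)s).
\]
On each isotypic component, $\Tr s$ has derivative $2\Tr f/\hbar$. Together with \eqref{eq:Z} and \eqref{eq:f}, this gives
\[
\dot{\mathcal K}=-4\tau\big((f-\arctan c)(T-c)\big)\le-4\|f-\arctan c\|^2 .
\]
The inequality $e^x\ge1+x$, in an eigenbasis of $s$, gives $\|B(t)\|^2\ge\|B(0)\|^2-2\tau(s\Phi_3(0))$. Therefore
\[
\mathcal K(t)-\mathcal K(0)\ge-2\hbar\,\tau\big(s(T(0)-c)\big)\ge-C\hbar\osc s ,
\]
where $\osc s$ is the diameter of the spectrum. It remains to prove $\osc s\lesssim1/\hbar$, uniformly in $t$.

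Let $\ell$ be a gap between consecutive eigenvalues of $s$, and $P$ the spectral projection below it. Set
\[
a^2=\textstyle\sum_k\|PZ_k(0)P^\perp\|_\HS^2,\qquad a'^2=\sum_k\|P^\perp Z_k(0)P\|_\HS^2 .
\]
By \eqref{eq:Z}, $2\Tr(P\Phi_3)$ equals $a^2-a'^2$ initially, and is at least $e^\ell a^2-e^{-\ell}a'^2$ at time $t$. The two values differ by $O(\hbar\dim V)=O(1)$. Hence
\begin{equation}\label{eq:gap}
(e^\ell-1)a^2+(1-e^{-\ell})a'^2\lesssim1 .
\end{equation}
For any operators $x,x'$,
\begin{equation}\label{eq:corner}
\Tr(P[x,x'])=\Tr(PxP^\perp x')-\Tr(Px'P^\perp x).
\end{equation}
Thus $|\Tr(P\lambda)|\le aa'$, and \eqref{eq:gap} implies
\begin{equation}\label{eq:log}
\ell\le2\log\big(1+C/|\Tr(P\lambda)|\big).
\end{equation}

The gaps with $\ell<1$ have total length at most $\dim V$. If $\ell\ge1$, then $a,a'\lesssim1$ by \eqref{eq:gap}. Let $z\in\C[\Gamma]$ be central. By (A2), $z=\sum za_ib_i$ is congruent modulo commutators in $\cS$ to $\sum b_iza_i\in e\cZ$. Taking traces in the simple modules shows that this element is $\Tr_R(z)e$. Evaluating at $B(0)$ and using \eqref{eq:corner}, we obtain
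\[
|\Tr(Pz)-\Tr_R(z)\Tr(Pe)|\lesssim a^2+a'^2+\hbar\dim V\lesssim1 .
\]
Hence $[PV]=\beta+n[R]$, with $0\le n\lesssim1/\hbar$ and with $\beta$ in a fixed finite set.

Distinct gaps give distinct pairs $(\beta,n)$. For fixed $\beta$, the numbers $\Tr(P\lambda)$ lie in an arithmetic progression whose step $\Tr_R\lambda$ has size comparable to $\hbar$. We use Proposition \ref{prop:initial}\,(iii) for the two terms closest to zero. Summing \eqref{eq:log}, we find
\[
\osc s\lesssim\frac1\hbar+\log\frac1\hbar+\sum_{1\le n\lesssim1/\hbar}\log\Big(1+\frac C{n\hbar}\Big)\lesssim\frac1\hbar .\qedhere
\]
\end{proof}

\section{The classical limit}\label{sec:limit}

In this section we fix a time $t$, a subsequence of $\hbar\to0$, and a free ultrafilter on it. All limits are taken along this ultrafilter.

\subsection{The limit algebra}

A sequence bounded in every $L^p$, $p<\infty$, defines an element of $\bigcap_pL^p$ of the tracial ultraproduct of the algebras $\End V$. Let $\fA$ be the von Neumann algebra generated there by $B$, $T$, and $\Gamma$.

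\begin{lemma}\label{lem:algebra}
There is a finite measure $\tilde\nu$ on $X\times[\theta_-,\theta_+]$, with coordinates $(x,\vartheta)$, such that $\fA\cong L^\infty(\tilde\nu;\End\cR)$ with its natural trace. Under this isomorphism, $B=b(x)$ and $T=\tan\vartheta$.
\end{lemma}

\begin{proof}
In the limit, $\Phi_j=\zeta_j$, so $\cS$ acts. By Lemma \ref{lem:diss}, $T$ is central. By \eqref{eq:bog}, an invariant element commuting with $Z_1,Z_2$ also commutes with $B$, and is therefore central. In particular, $\cZ$ is central.

Let $u=eue$ be a polynomial in $B$ and $\Gamma$. It commutes with $e\cS e=e\cZ$. Put $\hat u=\sum a_iub_i$. For $z\in\cS$,
\[
z\hat u=\sum_{i,k}a_k(b_kza_i)ub_i=\sum_{i,k}a_ku(b_kza_i)b_i=\hat uz .
\]
Thus $\hat u$ is central, and $\hat ue=u$. Applying this to the elements $b_iB_aa_k$ expresses each $B_a$ as a combination of elements of $\cS$ with central coefficients.

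Now decompose $\fA$ into factors. In almost every factor, $\cZ$ acts by scalars, so the image of $\cS$ is finite dimensional. This image contains the $B_a$ and is therefore the whole factor. By (A2), the factor is $\End R$, and $B$ defines a point of $X$. This point and the value of $T$ determine the factor, since $B,T,\Gamma$ generate $\fA$.
\end{proof}

If $\eta$ is a sequence bounded in $L^p$ for some $p>1$, its \emph{weak limit} $\wl\eta\in L^p(\fA)$ is defined by
\[
\tau(a\,\wl\eta)=\lim\tau(a\eta).
\]
Here $a$ runs over the sequences that are bounded in all $L^q$ and represent elements affiliated with $\fA$. The operation $\wl$ commutes with left and right multiplication by such $a$. Since $Y$ is central in the limit, $\wl D\varphi[\eta]=d\varphi(\wl\eta)$.

For $p=2$, the map $\wl$ is the orthogonal projection from the Hilbert space ultraproduct onto $L^2(\fA)$. We say that $\eta$ \emph{converges strongly} if $\lim\|\eta\|=\|\wl\eta\|$. In that case, $\lim\langle\eta,\eta'\rangle=\langle\wl\eta,\wl\eta'\rangle$ for every $\eta'$ bounded in $L^2$. Strong convergence is preserved by $D\varphi$ and by multiplication with uniformly bounded $a$ as above.

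\subsection{The limit current}

Let $u$ be the real or imaginary part of an element of $\cZ$, for any regular complex structure. By Lemma \ref{lem:moments}, $\xi_u=\wl\nabla u$ exists. By \eqref{eq:moment} and the centrality of $T$, it satisfies $d\Phi_j(\xi_u)=0$. It therefore projects to a vector $v_u\in T_xX$.

For another such element $u'$, the bracket $\{u',u\}$ is the derivative of the polynomial $u'$ in the direction $\nabla u$. Hence it is bounded in $L^{3/2}$, and $\wl\{u',u\}=du'(v_u)$. By antisymmetry, there is a bivector field $\Pi(x,\vartheta)\in\Lambda^2T_xX$ with
\begin{equation}\label{eq:Pi}
\wl\{u',u\}=du'(v_u)=\Pi(du',du).
\end{equation}
The same formula holds for Schwartz functions of $Y$.

Let $\nu$ be the projection of $\tilde\nu$ to $X$, and define a current of finite mass in $\R^6$ by
\[
S(\varphi\,d\psi\wedge d\chi)=\int\varphi\,\Pi(d\psi,d\chi)\,d\tilde\nu=\lim\tau\big(\varphi(Y)\{\psi(Y),\chi(Y)\}\big).
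\]
Commutators are traceless, so $\partial S=0$.

\begin{proposition}\label{prop:current}
The current $S$ is a Lagrangian integral cycle in $X$. Its angle lies in $[\theta_-,\theta_+]$, and $\nu=\cos\theta\,\|S\|$.
\end{proposition}

\begin{proof}
In the limit, $(\Phi_j-\zeta_j)/\hbar$ equals $0,1,\tan\vartheta$ for $j=1,2,3$. Apply Lemma \ref{lem:bracket} and \eqref{eq:Pi} in each regular complex structure. We obtain
\begin{equation}\label{eq:constraint}
\omega_1(\Pi)=0,\qquad\omega_2(\Pi)=1,\qquad\omega_3(\Pi)=\tan\vartheta .
\end{equation}
Averaging over $\vartheta$, we see that it suffices to prove integrality.

Let $h\in C_c^\infty(\R^6;\R^3)$, and restrict the tuple $h(Y)$ to $eV$. Its commutators $F$ satisfy $\Tr|F|\lesssim1$ and $\Tr|F|^2\lesssim\hbar^{1-\kappa}$ for every $\kappa>0$, by Lemma \ref{lem:moments}. Since $e$ has rank one in $R$, the trace $2\pi\hbar\Tr_{eV}$ has the same limit as $\tau$ on scalar symbols. Lemma \ref{lem:integral} below shows that $h_\#S$ is integral.

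Take $h=(h',h_3)$, where $h'$ agrees near $\operatorname{spt}h_3$ with a coordinate projection $\pi\colon\R^6\to\R^2$. For almost every $z$, the slice $\langle S,\pi,z\rangle$ is a finite signed measure, and it takes integer values on the sets $\{h_3>r\}$, $r>0$. Letting $h_3$ run through a countable dense family shows that it takes integer values on all open sets. It is therefore a finite integer combination of Dirac masses. The rectifiable slices theorem \cite{Whi}, \cite[Section 8]{AK} implies that $S$ is integral.
\end{proof}

Note that $S$ is determined by $\nu$. The measure determines the tangent plane, the condition $\omega_2>0$ fixes the orientation, and then the density is known.

\subsection{The mean curvature}

Write $\mu=\|S\|$ and $I_\theta=\cos\theta\,I_2+\sin\theta\,I_3$. On the tangent plane $\vec S$, the map $I_\theta$ is rotation by $\pi/2$.

\begin{proposition}\label{prop:H}
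Suppose that $\cD(t)$ is bounded along the subsequence.
\begin{enumerate}
\item We have $\vartheta=\theta(x)$ and $\Pi=\sec\theta\,\vec S$ almost everywhere.
\item The weak limit $\xi_f=\wl\nabla f$ is horizontal. It projects to $v=-\sec\theta\,I_\theta\nabla\theta$, where $\nabla\theta\in L^2(\mu)$ is the weak tangential gradient of $\theta$.
\item The varifold of $S$ has mean curvature $H=J\nabla\theta$, and $I_3v=H+\tan\theta\,\nabla\theta$.
\item The sequences $\nabla Y_a$ converge strongly.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $U-T\to0$, we have $f=\vartheta$ in $\fA$. By \eqref{eq:moment}, $\xi_f$ is tangent to the level set. By \eqref{eq:f}, $\delta^*\nabla f=\eps(T-U)\to0$. So $\xi_f$ is horizontal. Let $v$ be its projection.

For smooth $k$, let $S_k$ be the current $\int k(\vartheta)\Pi\,d\tilde\nu$. Passing to the limit in
\[
\tau\big(k(f)\{\psi(Y),\chi(Y)\}\big)=\tau\big(\psi(Y)\{\chi(Y),k(f)\}\big)
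\]
gives, for every test $1$-form $\alpha$,
\begin{equation}\label{eq:Sk}
S_k(d\alpha)=\int k'(\vartheta)\,\alpha(v)\,d\tilde\nu .
\end{equation}
Thus $S_k$ and $\partial S_k$ are normal currents whose masses are absolutely continuous with respect to the rectifiable measure $\mu$. Such currents are tangent to $\mu$ almost everywhere \cite[Theorem 5.10]{AM}. Varying $k$, we find that $\Pi(x,\vartheta)$ is a multiple of $\vec S(x)$. Then \eqref{eq:constraint} gives (i). Taking $k(\vartheta)=\vartheta$ shows that $v$ is tangent to $S$. Defining $\nabla\theta$ as in (ii), we can rewrite \eqref{eq:Sk} as
\[
\int k(\theta)\,d\alpha(\vec S)\,d\mu=-\int k'(\theta)\,\alpha(I_\theta\nabla\theta)\,d\mu .
\]
This is the integration by parts formula that characterizes the weak gradient.

For a vector field $W$ and a Lagrangian plane, $\operatorname{div}_{\vec S}W=\operatorname{Re}\big(e^{-i\theta}d(\iota_W\Omega)(\vec S)\big)$. Applying the last formula with $k=\cos$ and $k=\sin$ gives
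\[
\int\operatorname{div}_{\vec S}W\,d\mu=-\int\langle(\cos\theta\,I_3-\sin\theta\,I_2)W,I_\theta\nabla\theta\rangle\,d\mu=-\int\langle W,J\nabla\theta\rangle\,d\mu .
\]
Together with $I_3I_\theta=-\cos\theta\,I_1-\sin\theta$, this proves (iii).

For (iv), let $A=u_1+iu_2$ be a generator of $\cZ$. Identity \eqref{eq:bog} reads
\[
\|\nabla u_1\|^2+\|\nabla u_2\|^2=\|\nabla u_1+I_3\nabla u_2\|^2+2\tau(T\{u_1,u_2\}).
\]
The complex components of $\nabla u_1+I_3\nabla u_2$ are $\{Z_k,A\}$. These are sums of terms $p_i(\lambda-\zeta_\C)q_i/\hbar$, and so converge strongly. The last term tends to $2\int\tan\theta\,\Pi(du_1,du_2)\,d\nu$. Since $\Pi$ is simple,
\[
\omega_3(\xi_{u_1},\xi_{u_2})=\omega_3(v_{u_1},v_{u_2})=\omega_3(\Pi)\,\Pi(du_1,du_2)=\tan\theta\,\Pi(du_1,du_2).
\]
Hence the right side converges to $\|\xi_{u_1}+I_3\xi_{u_2}\|^2+2\int\omega_3(\xi_{u_1},\xi_{u_2})\,d\nu$, which is $\|\xi_{u_1}\|^2+\|\xi_{u_2}\|^2$.
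\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Brakke's inequality}

For Schwartz $\varphi$, Lemma \ref{lem:moments} gives $|\partial_t\tau(\varphi(Y))|\lesssim\|\nabla f\|$ on bounded time intervals. By Lemma \ref{lem:diss} and the Arzel\`a--Ascoli theorem, we may pass to a subsequence along which $\tau(\varphi(Y(t)))$ converges for all $t$ and $\varphi$.

Thus the measure $\nu=\nu_t$ of Section \ref{sec:limit} does not depend on the ultrafilter, and is continuous in $t$. The cycle $S=S_t$ is determined by $\nu_t$, and $S_0=L$. The masses of the $S_t$ are uniformly bounded. If $t_j\to t$, any limit of $S_{t_j}$ is an integral cycle satisfying the conclusions of Proposition \ref{prop:current} for $\nu_t$, since these are linear constraints. Hence $S_t$ is weakly continuous.

Let $G(s)=\sqrt{1+s^2}$, so that $G(U)=\sec f$ and $G'(U)=\sin f$. Fix a real $\chi\in C_c^\infty(\R^6)$, and put
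\[
\varphi=\chi^2,\qquad\Psi=\chi(Y)^2,\qquad m_\hbar(t)=\tau(\Psi G(T)).
\]

\begin{lemma}\label{lem:local}
Uniformly on bounded time intervals, $\dot m_\hbar\le C\cD^{1/2}+o(1)\cD$. Along any subsequence for which $\cD(t)$ is bounded,
\[
\limsup\dot m_\hbar(t)\le\int\big(d\varphi(H)-\varphi|H|^2\big)\,d\|S_t\| .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:T},
\[
\dot m_\hbar=\tau(\dot\Psi G(T))+\eps^{-1}\tau\big((G^{[1]}(\mathsf L_T,\mathsf R_T)\Psi)(U-T)\big).
\]
We have
\[
\|G^{[1]}(\mathsf L_T,\mathsf R_T)\Psi-\Psi G'(T)\|\lesssim\|[T,\Psi]\|\lesssim\hbar^{-\kappa}\|\delta T\| .
\]
Replacing the first expression by $\Psi G'(T)$ therefore costs $O(\hbar^{-\kappa}\eps^{1/2})\cD=o(1)\cD$.

Next, Lemmas \ref{lem:diss} and \ref{lem:moments} give
\[
\|[\chi(Y),f]\|_\infty\lesssim\hbar^{-\kappa}\|\delta f\|_\infty\lesssim\hbar^{1/2-\kappa}\|\nabla f\|\lesssim\hbar^{1/4-\kappa}.
\]
Let $\mathsf K$ be a smooth positive function of $\mathsf L_f$ and of right multiplication by a uniformly bounded Hermitian operator. Fourier expansion shows that the commutator of $\mathsf K^{1/2}$ with $\mathsf L_{\chi(Y)}$ has norm $o(1)$. Hence
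\begin{equation}\label{eq:pos}
\operatorname{Re}\langle\eta,\Psi\,\mathsf K\eta\rangle\ge\|\chi(Y)\mathsf K^{1/2}\eta\|^2-o(1)\|\eta\|^2 .
\end{equation}
Apply this with $\eta=U-T$ and $\mathsf K=(G')^{[1]}(\mathsf L_U,\mathsf R_T)$. It allows us to replace $G'(T)$ by $G'(U)=\sin f$ in an upper bound, again at a cost $o(1)\cD$. By \eqref{eq:f},
\[
\eps^{-1}\tau(\Psi\sin f\,(U-T))=-\tau(\nabla\Psi\,\sin f\,\nabla f)-\tau(\Psi\,\nabla(\sin f)\,\nabla f).
\]
Using \eqref{eq:pos} with $\eta=\nabla f$ and $\mathsf K=\sin^{[1]}(\mathsf L_f,\mathsf R_f)$, we arrive at
\[
\dot m_\hbar\le\tau(\dot\Psi G(T))-\operatorname{Re}\tau(\nabla\Psi\,\sin f\,\nabla f)-\|\chi(Y)\mathsf K^{1/2}\nabla f\|^2+o(1)\cD .
\]
Since $\|\dot\Psi\|_{3/2}\lesssim\|\nabla f\|$ and $\|\nabla\Psi\|\lesssim1$, the first assertion follows.

Now let $\cD(t)$ be bounded, and apply Proposition \ref{prop:H}. We have $\wl\dot\Psi=d\varphi(I_3v)$, so the first term tends to
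\[
\int\big(d\varphi(H)+\tan\theta\,\langle\nabla\varphi,\nabla\theta\rangle\big)\,d\mu .
\]
The sequence $\nabla\Psi$ converges strongly, and its limit projects to $-\sec\theta\,I_\theta\nabla\varphi$. As $\xi_f$ is horizontal, the second term tends to $-\int\tan\theta\,\langle\nabla\varphi,\nabla\theta\rangle\,d\mu$. Finally, by lower semicontinuity,
\[
\lim\|\chi(Y)\mathsf K^{1/2}\nabla f\|^2\ge\int\varphi\cos\theta\,|v|^2\,d\nu=\int\varphi|H|^2\,d\mu .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We pass to the limit by Fatou's lemma, as in \cite{Ilm}. For almost every $t$ we have $\liminf\cD(t)<\infty$, so Proposition \ref{prop:H} applies. This gives (i), and $\int_0^\infty\!\int|H|^2\,d\|S_t\|\,dt<\infty$.

Fix $\epsilon>0$. The functions $|m_\hbar(t)-\|S_t\|(\varphi)|-\epsilon\cD(t)$ are locally bounded above. Their upper limit is nonpositive for every $t$, by Proposition \ref{prop:H}\,(i). Since $\int\cD\,dt\lesssim1$ and $\epsilon$ is arbitrary,
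\begin{equation}\label{eq:L1}
m_\hbar(t)\to\|S_t\|(\varphi)\qquad\text{in }L^1_{\mathrm{loc}}([0,\infty)).
\end{equation}
Convergence also holds at $t=0$, by Proposition \ref{prop:initial}.

By Lemma \ref{lem:local}, the functions $\dot m_\hbar-\epsilon\cD$ are also locally bounded above for small $\hbar$. Their upper limit is at most $\int(d\varphi(H)-\varphi|H|^2)\,d\|S_t\|$ for almost every $t$. Integrating and letting $\epsilon\to0$, we obtain \eqref{eq:brakke} for $\|S_t\|$, for almost all $t_1<t_2$ and for $t_1=0$. By approximation, it holds for all nonnegative $\varphi\in C_c^2(X)$. Let $\mu_t$ be the left-continuous representative of $\|S_t\|$, with $\mu_0=\|L\|$. Then \eqref{eq:brakke} holds for all times, and $\mu_t\ge\|S_t\|$ by lower semicontinuity of mass.

Far out in $X$, the Hessian of the radial coordinate $r$ has nonnegative trace on every $2$-plane. Let $\psi\ge0$ be a convex function of $r$ that vanishes on a large compact set containing $L$ and is linear at infinity. Test \eqref{eq:brakke} with $\psi$, cut off at radius $r_0$. The error is $O(1/r_0)$, so $\mu_t(\psi)=0$. Thus the supports stay in a compact set, and $S_t$ is flat continuous and homologous to $L$. All the conditions of Definition \ref{def:flow} hold.

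For (ii) we use the argument of \cite{AS}. Let $L_t$ be the classical embedded flow and $d_t=\operatorname{dist}(\cdot,L_t)^2$. In a tubular neighborhood, $\partial_td_t-\operatorname{tr}_PD^2d_t\le Cd_t$ for every $2$-plane $P$. If $\mu_{t_1}$ is supported on $L_{t_1}$, shrinking spheres confine the support to this neighborhood for a short time. The time-dependent form of \eqref{eq:brakke} and Gr\"onwall's inequality then give $\mu_t(d_t)=0$. By left continuity, $\operatorname{spt}\mu_t\subset L_t$ throughout. The constancy theorem and the continuity of $S_t$ give $S_t=L_t$.

For (iii), the argument for \eqref{eq:L1} also gives
\[
\|f-\arctan c\|^2\to\int(\theta-\bar\theta)^2\,d\nu_t\qquad\text{in }L^1_{\mathrm{loc}} .
\]
Since $\cos\theta$ is bounded below, Proposition \ref{prop:long} implies $\int_0^\infty\E\,dt<\infty$. By \eqref{eq:brakke}, $\E$ is nonincreasing, so $\E(t)=o(1/t)$.

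Every limit of $S_t$ as $t\to\infty$ is therefore a $\phi$-calibrated integral cycle homologous to $L$. By King's theorem \cite{Kin}, it is a positive combination of compact $I_{\bar\theta}$-holomorphic curves. The classes of these curves are linearly independent, so the limit $S_\infty$ is unique. Finally, $\mu_t\ge\|S_t\|$ and $\mu_t(X)\to\|S_\infty\|(X)$. Hence $\mu_t\rightharpoonup\|S_\infty\|$.
\end{proof}

\subsection{Eventual smoothness}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
The hypothesis forces $S_\infty$ to be a single smooth sphere of multiplicity one. The flows $(\mu_{t+t_0})_t$ converge to this static sphere as $t_0\to\infty$. Brakke's local regularity theorem \cite{Bra,Ton} gives smoothness for large times and smooth convergence. In the Eguchi--Hanson space, $H_2(X;\mathbf Z)$ is generated by a class of square $-2$. Thus $[L]$ is a generator, and the hypothesis holds.
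\end{proof}

\appendix
\section{Integrality}

The following lemma explains why no diffuse current arises in the limit. The integer in its proof is half the signature of a Hermitian matrix, as in \cite{BD}.

\begin{lemma}\label{lem:integral}
Let $y=(y_1,y_2,y_3)$ be a sequence of triples of Hermitian matrices of size $O(1/\hbar)$, uniformly bounded in operator norm. Suppose that their commutators $F$ satisfy $\Tr|F|\lesssim1$ and $\Tr|F|^2\lesssim\hbar^{1-\kappa}$ for every $\kappa>0$. Suppose also that
\[
2\pi\hbar\Tr\big(\varphi(y)\{\psi(y),\chi(y)\}\big)\to S'(\varphi\,d\psi\wedge d\chi)
\]
for a compactly supported $2$-cycle $S'$ of finite mass in $\R^3$. Then $S'$ is integral.
\end{lemma}

\begin{proof}
Write $S'=\partial(g[\R^3])$, with $g$ a compactly supported function of bounded variation. We show that $g$ is integer valued on an arbitrary ball $K$.

Plancherel's theorem in $z$ and \eqref{eq:duh} give, for Schwartz functions $\varphi,\psi$,
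\begin{gather}
\int\varphi(y-z)^*\varphi(y-z)\,dz=\|\varphi\|_{L^2}^2\cdot1,\label{eq:P1}\\
\int\|\varphi(y-z)\psi(y-z)-(\varphi\psi)(y-z)\|_\HS^2\,dz\lesssim\|F\|_\HS^2\,\big\||k\hat\varphi|*|k\hat\psi|\big\|_{L^2}^2 .\label{eq:P2}
\end{gather}
The operator $\varphi(y)$ depends only on the values of $\varphi$ near a fixed cube \cite{And}. Choose a cutoff $\eta$ equal to $1$ on so large a ball that $\eta(y-z)=\eta^2(y-z)=1$ for $z\in K$. For $0<m\le1$, define
\[
n(x)=\frac{\eta(x)\,x}{\sqrt{|x|^2+m^2}},\qquad N_a=n_a(y-z),\qquad g_m(z)=\frac3{2i}\Tr(N_1[N_2,N_3]).
\]
A dyadic decomposition gives $|k\hat n(k)|\lesssim(1+|k|)^{-2}(1+m|k|)^{-4}$. By Young's inequality, the right side of \eqref{eq:P2} is $O(\|F\|_\HS^2/m)$ for components of $n$.

\emph{Step 1: small scales.} Let $\mathsf G=\sum\sigma_a\otimes N_a$, where the $\sigma_a$ are the Pauli matrices. Then $2g_m=\Tr\frac12(3\mathsf G-\mathsf G^3)$. For real $x$, the number $\frac12(3x-x^3)$ is within $C(x^2-1)^2$ of $\pm1$. As $\mathsf G$ has even size, $g_m$ is within $C\|\mathsf G^2-1\|_\HS^2$ of an integer.

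The operator $\mathsf G^2-1$ consists of $\sum N_a^2-1$ and the commutators $[N_a,N_b]$. Since $\|\eta^2-|n|^2\|_{L^2}^2\lesssim m^3$, \eqref{eq:P1} and \eqref{eq:P2} give
\[
\int_K\operatorname{dist}(g_m,\mathbf Z)\,dz\lesssim\hbar^{-1}m^3+\hbar^{1-\kappa}m^{-1}.
\]
This tends to zero for $m=\hbar^{1/2}$.

\emph{Step 2: changing the scale.} The derivative $\partial_mg_m$ is a cyclic sum of terms $\frac3{2i}\Tr(\partial_mN_1[N_2,N_3])$. Since $\|\partial_mn\|_{L^2}^2\lesssim m$, \eqref{eq:P1}, \eqref{eq:P2}, and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:crude}
\int_K|\partial_mg_m|\,dz\lesssim(m/\hbar)^{1/2}(\hbar^{1-\kappa}/m)^{1/2}\le\hbar^{-\kappa}.
\end{equation}

For larger $m$ we remove the loss. Express $[N_2,N_3]$ through $Dn_2$, $Dn_3$, and $F$, and reorder the exponentials by \eqref{eq:duh}. Up to an error $O(m^{-C}\Tr|F|^2)$, the derivative $\partial_mg_m$ is then a sum of terms $\Tr(\alpha(y-z)F)$. Here $\alpha$ is a product of a component of $\partial_mn$ and two first derivatives of $n$, so $|\alpha|\lesssim m(|x|+m)^{-4}$.

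Write $\alpha=\varphi\psi$, where $\varphi$ is $m^{1/2}(|x|^2+m^2)^{-1}$ times a larger cutoff. Both factors are bounded in $L^2(\R^3)$. Up to the same error, each term equals $\Tr(\varphi(y-z)F\psi(y-z))$. By the polar decomposition of $F$ and \eqref{eq:P1}, its integral in $z$ is bounded by $C\Tr|F|$. Hence
\begin{equation}\label{eq:fine}
\int_K|\partial_mg_m|\,dz\lesssim1+m^{-C}\hbar^{1-\kappa}.
\end{equation}
Choose $\beta>0$ small and $\kappa<\beta$. Use \eqref{eq:crude} on $[\hbar^{1/2},\hbar^\beta]$ and \eqref{eq:fine} above $\hbar^\beta$. With Step 1, we obtain for each fixed $m$
\[
\int_K\operatorname{dist}(g_m,\mathbf Z)\,dz\lesssim m+o(1).
\]

\emph{Step 3: the limit.} For fixed $m$, the functions $g_m$ are uniformly Lipschitz. By hypothesis and Stokes' theorem, they converge on $K$ to
\[
\frac3{4\pi}\int g(x)\,\frac{m^2}{(|x-z|^2+m^2)^{5/2}}\,dx ,
\]
provided the ball on which $\eta=1$ also contains $\operatorname{spt}g-K$. This kernel is an approximate identity. Letting $m\to0$ shows that $g$ is integer valued on $K$.
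\end{proof}

\end{document}
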